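\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\pa{\partial}
\def\om{\omega}
\def\ep{\epsilon}
\def\les{\lesssim}
\def\Lb{\underline{L}}
\def\cE{\mathcal{E}}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}^2}
\newcommand{\nabb}{\mbox{$\nabla \mkern-13mu /$\,}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{On the behavior at null infinity of large defocusing semilinear waves in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a partial regularity theorem at null infinity for large solutions of the defocusing semilinear wave equation in $\R^{1+3}$ with power $2<p<3$. Near the light cone the solution decays like $t^{-1}$ and has a continuous radiation field, outside a set of directions of Hausdorff dimension less than $2$. No direction is exceptional when $p\geq 1+\sqrt2$. The solution also converges to a free wave in the energy norm, up to a defect carried by a set of directions of dimension less than $2$. There is no defect when $p\geq\frac73$. For large data, linear decay was previously known for $p>\frac{1+\sqrt{17}}{2}$, and scattering in energy space for $p>2.3542$.
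\end{abstract}

\section{Introduction}

This paper concerns the long time behavior of large real solutions to the defocusing semilinear wave equation
\begin{equation}\label{eq:NLW}
\Box\phi=|\phi|^{p-1}\phi,\quad \phi(0,x)=\phi_0(x),\quad \pa_t\phi(0,x)=\phi_1(x)
\end{equation}
in $\R^{1+3}$, where $\Box=-\pa_t^2+\Delta$ and $2<p<3$.

Solutions of finite energy exist globally \cite{GV}. One then asks whether they decay like free waves, and whether they converge to free waves. A free wave has size $t^{-1}$ along an outgoing light ray, and the corresponding potential $t^{1-p}$ is integrable exactly when $p>2$. Near the light cone, $p>2$ is therefore the natural range for both questions; see \cite{Kadar} for a discussion in the small data case. The large data theory has stopped well short of it.

For $p\geq3$ both questions are handled by the conformal energy \cite{Strauss,BS}. Pecher \cite{Pecher} reached part of the range $p<3$. Using the $r$-weighted estimates of Dafermos and Rodnianski \cite{DR}, Yang \cite{Y2} proved that solutions decay like free waves when $p>\frac{1+\sqrt{17}}{2}\approx2.56$. For $2<p\leq\frac{1+\sqrt{17}}{2}$ he obtained along the light cone a rate $t^{-\alpha}$ with $\alpha<0.6$. Wei and Yang \cite{WY} introduced new multipliers that give weaker pointwise bounds for $1<p\leq2$, as well as the decay $t^{1-p}$ of the potential energy for $1<p\leq3$.

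Scattering in energy space was proved in \cite{Y2} for $p>2.3542$. In \cite{Y1} Yang conjectured that the sharp condition for scattering in $d$ space dimensions is $p>1+\frac4d$, which reads $p>\frac73$ here. For data that only have finite energy, Shen \cite{Shen} proved scattering outside every forward light cone when $3<p<5$.

We show that for every $p>2$ both questions have a positive answer at null infinity in almost every direction, and we bound the dimension of the exceptional directions. As in \cite{WY}, the data are measured by
\[
\cE_{k,\gamma}=\int_{\R^3}\sum_{l\leq k}(1+|x|)^{\gamma+2l}\big(|\nabla^{l+1}\phi_0|^2+|\nabla^l\phi_1|^2\big)+(1+|x|)^\gamma|\phi_0|^{p+1}\,dx .
\]
Let
\[
d_1=\frac{2(1+2p-p^2)}{p-1},\qquad d_0=\frac{2(7-3p)}{(p-1)^2}.
\]
Both numbers equal $2$ at $p=2$ and are less than $2$ for $2<p<3$. They vanish at $p=1+\sqrt2$ and at $p=\frac73$ respectively. We write $\mathcal H^d$ for Hausdorff measure.

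\begin{Thm}\label{thm:pt}
Let $2<p<3$, and assume that $\cE_{1,\gamma}<\infty$ for some $\gamma>\frac{5-p}{p-1}$ with $\gamma\geq p-1$. For every $U>0$ there is a closed set $\Sigma_U\subset\Sp$ with the following properties.
\begin{itemize}
\item[(i)] If $p\geq1+\sqrt2$ then $\Sigma_U$ is empty. If $p<1+\sqrt2$ then $\mathcal H^{d_1}(\Sigma_U)=0$.
\item[(ii)] For every compact $A\subset\Sp\setminus\Sigma_U$ there is a constant $C$ such that
\[
|\phi(t,x)|\leq C(1+t+|x|)^{-1}\quad\text{when }\ 0\leq t\leq|x|+U,\quad \frac{x}{|x|}\in A.
\]
\item[(iii)] As $r\to\infty$, the functions $r\phi(u+r,r\om)$ converge locally uniformly on $(-\infty,U]\times(\Sp\setminus\Sigma_U)$ to a continuous function $\Psi(u,\om)$.
\end{itemize}
\end{Thm}

\begin{Thm}\label{thm:en}
Let $2<p<3$ and $\cE_{0,p-1}<\infty$. There are a free wave $\phi_+$ of finite energy and a finite measure $\mu_*\geq0$ on $\Sp$ such that
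\begin{equation}\label{eq:defect}
\lim_{t\to\infty}\frac12\int_{\R^3}\eta\Big(\frac{x}{|x|}\Big)|\nabla_{t,x}(\phi-\phi_+)(t,x)|^2dx=\int_{\Sp}\eta\,d\mu_*,\qquad\forall\,\eta\in C(\Sp).
\end{equation}
\begin{itemize}
\item[(i)] If $p\geq\frac73$ then $\mu_*=0$, that is, $\phi$ scatters in $\dot H^1\times L^2$.
\item[(ii)] If $p<\frac73$ then $\mu_*$ is carried by a Borel set of Hausdorff dimension at most $d_0$.
\end{itemize}
\end{Thm}

Some comments are in order.

\begin{Remark}
By Theorem \ref{thm:pt}, for every $p>2$ the solution is $O(t^{-1})$ along every null geodesic whose direction avoids a set of measure zero. From the Strauss exponent $1+\sqrt2$ of \cite{John} onwards, endpoint included, this holds along all null geodesics. The lower bound $\frac{5-p}{p-1}$ for $\gamma$ is the scale invariant one, as in \cite{Y2}. It allows the data class $\cE_{1,2}$ of \cite{WY} when $p>\frac73$, and $\cE_{1,3}$ for all $p>2$.
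\end{Remark}

\begin{Remark}
Theorem \ref{thm:en}(i) gives, for the energy norm, the three-dimensional range conjectured in \cite{Y1} together with its endpoint. Below $\frac73$ the measure $\mu_*$ is singular. Hence for each $\ep>0$ the solution converges to $\phi_+$ in energy over a closed set of directions of area greater than $4\pi-\ep$. For radial data $\Sigma_U$ and $\mu_*$ are rotation invariant, so both are trivial for every $p>2$.
\end{Remark}

\begin{Remark}
We do not decide whether $\Sigma_U$ can be nonempty for $p<1+\sqrt2$, or whether $\mu_*$ can be nonzero for $p<\frac73$. The constant in Theorem \ref{thm:pt} depends on $U$, so nothing new is claimed about pointwise decay at timelike infinity. In particular, the question in \cite{WY} about growth at timelike infinity for $p$ near $1$ is not addressed.
\end{Remark}

We now describe the proofs. Let $r=|x|$, $u=t-r$ and $\psi=r\phi$. In \cite{Y2,WY} the nonlinear term of the representation formula is bounded through the flux of potential energy across a backward light cone. That bound is the same for every direction. We use the quadratic terms of the weighted energy identity instead. The multiplier $r^{p-1}(\pa_t+\pa_r)$ shows that
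\begin{equation}\label{eq:nu}
d\nu=\big(r^{p-1}|(\pa_t+\pa_r)\psi|^2+r^{p-4}|\nabla_\om\psi|^2\big)\,du\,dr\,d\om
\end{equation}
is a finite measure on each strip $|u|\leq U$. Inside the strip, a backward light cone meets the sphere of radius $r$ in a circle of angular radius $O(r^{-1/2})$. Averages over circles are controlled by the Dirichlet integral, up to a logarithm. The integral over the cone can therefore be estimated by the mass of $\nu$ near a single ray. This leads to an $\ep$-regularity criterion: if $\nu$ has small $d_1$-dimensional density at a direction, then $\psi$ is bounded up to null infinity near that direction. A covering argument finishes the proof. This scheme is borrowed from the partial regularity theory of Caffarelli, Kohn and Nirenberg \cite{CKN}.

For Theorem \ref{thm:en} we must rule out a loss of energy to infinite frequency. We measure this loss by mollifying in time, as in the work on Onsager's conjecture \cite{CET}. After time $\tau$ the energy moves by an angle of at most about $\tau^{-(p-1)/2}$. On caps of this size that hold little energy, the transfer to high frequencies is integrable in time, and only few caps can hold much energy. For $p>\frac73$ no caps are needed, and the result is close to earlier work: it uses only known weighted estimates and a Sobolev inequality. At $p=\frac73$ we also use that frequencies below $t^{p-2}$ no longer exchange energy after time $t$. This step is in the spirit of Tsutsumi and Yajima \cite{TY}.

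\section{Preliminaries and notations}

We work in $t\geq0$ and write
\[
r=|x|,\quad \om=\frac xr,\quad u=t-r,\quad v=t+r,\quad L=\pa_t+\pa_r,\quad \Lb=\pa_t-\pa_r,\quad\psi=r\phi .
\]
The gradient and the Laplacian of the unit sphere are $\nabla_\om$ and $\Delta_\om$, and $\nabb=r^{-1}\nabla_\om$. Equation \eqref{eq:NLW} becomes
\begin{equation}\label{eq:psi}
L\Lb\psi=r^{-2}\Delta_\om\psi-N,\qquad N=r^{1-p}|\psi|^{p-1}\psi .
\end{equation}
In the coordinates $(u,r,\om)$ we have $L=\pa_r$. Unless another measure is shown, integrals at a fixed time are taken with respect to $dr\,d\om=du\,d\om$, and spacetime integrals with respect to $dt\,dr\,d\om=du\,dr\,d\om$. There is no factor $r^2$.

Distances on $\Sp$ are chordal. We denote by $B(\om_0,\rho)$ the closed cap of radius $\rho$, whose area is $\pi\rho^2$, and by $\langle f\rangle_{\om_0,\vartheta}$ the mean of $f$ over the circle $|\om-\om_0|=\vartheta$. The letter $\tau$ always stands for a power of $2$.

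We use the standard Cauchy theory \cite{Jorgens,GV}. If $\cE_{0,0}<\infty$, then $(\phi,\pa_t\phi)$ is continuous in time with values in $(\dot H^1\cap L^{p+1})\times L^2$, and it depends continuously on the data on bounded time intervals. Smooth compactly supported data give $C^2$ solutions, so the multiplier computations below extend to finite energy solutions by approximation. If $\cE_{1,0}<\infty$, then $\nabla\phi$ is continuous in time with values in $H^1$, and $\phi$ is a continuous function.

Let $\phi^{lin}$ be the free wave with data $(\phi_0,\phi_1)$, and let $\psi^{lin}=r\phi^{lin}$. We need the representation formula in the following classical form (compare \cite{John}).

\begin{Lem}\label{lem:rep}
Assume $\cE_{1,0}<\infty$, and let $q=(t_0,r_0\om_0)$ with $r_0>0$ have null coordinates $u_0,v_0$. Then
\begin{equation}\label{eq:rep}
\psi(q)=\psi^{lin}(q)-\frac12\iint_{\mathcal R(q)}\langle N\rangle_{\om_0,\vartheta}\,du\,dr,\qquad \mathcal R(q)=\{t\geq0,\ u\leq u_0\leq v\leq v_0\},
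\end{equation}
where
\begin{equation}\label{eq:theta}
\vartheta^2=\frac{(u_0-u)(v_0-v)}{r\,r_0}\leq\frac{2(u_0-u)}{r}.
\end{equation}
\end{Lem}
\begin{proof}
Let $\tilde r=|x-r_0\om_0|$. The Duhamel term of $\phi(q)$ is $-\frac1{4\pi}\int_{\tilde r\leq t_0}\tilde r^{-1}(|\phi|^{p-1}\phi)(t_0-\tilde r,x)\,dx$. If $\varphi$ is the angle around the axis $\om_0$, then $dx=r_0^{-1}r\tilde r\,dr\,d\tilde r\,d\varphi$. With $t=t_0-\tilde r$, the triangle inequalities between $r$, $r_0$ and $\tilde r$ read $u\leq u_0\leq v\leq v_0$. Finally $rr_0|\om-\om_0|^2=\tilde r^2-(r_0-r)^2=(u_0-u)(v_0-v)$, and $v_0-v\leq v_0-u_0=2r_0$.
\end{proof}

\begin{Lem}\label{lem:lin}
Assume $\cE_{1,\gamma}<\infty$ with $\gamma>1$, and let $\beta=\frac{\gamma-1}{2}$. Then $|\psi^{lin}|\leq C_0(1+|u|)^{-\beta}$ for some constant $C_0$. As $r\to\infty$, $\psi^{lin}$ converges locally uniformly in $(u,\om)$ to a continuous function.
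\end{Lem}
\begin{proof}
Suppose first that the data are supported in $|x|\leq2$. Then $\psi^{lin}$ is supported in $|u|\leq2$. By Sobolev embedding and the bound $t|\phi^{lin}|\les\|\nabla^2\phi_0\|_{L^1}+\|\nabla\phi_1\|_{L^1}$, it is bounded by the $H^2\times H^1$ norm of the data. The convergence follows from Kirchhoff's formula for smooth data, and then by density.

In general, cut the data into pieces supported in $|x|\leq 2$ and in $2^{j-1}\leq|x|\leq2^{j+1}$, $j\geq1$. By Hardy's inequality and rescaling, the $j$-th piece contributes $O(2^{-j\beta})$ to $\psi^{lin}$, and only in $|u|\leq2^{j+1}$. Now sum over $j$.
\end{proof}

We also use the radiation field theorem \cite{Fr,DKM}. For every $G\in L^2(\R\times\Sp)$ there is a free wave $\phi_+$ of finite energy such that $\psi_+=r\phi_+$ satisfies
\begin{equation}\label{eq:rad}
\lim_{t\to\infty}\int|\pa_t\psi_+-G(t-r,\om)|^2+|L\psi_+|^2+|\nabb\psi_+|^2=0 .
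\end{equation}

\section{Weighted energy estimates near the light cone}

Define
\[
V=\frac{2}{p+1}r^{1-p}|\psi|^{p+1},\qquad \ell=|L\psi|^2+|\nabb\psi|^2+V,\qquad e=e_0[\psi]+\frac V2,
\]
where, for any function $w$,
\begin{equation}\label{eq:e0}
e_0[w]=\frac12\big(w_t^2+w_r^2+|\nabb w|^2\big)=w_t^2-w_tLw+\frac12\big(|Lw|^2+|\nabb w|^2\big).
\end{equation}
The integral of $e$ at a fixed time is the conserved energy. Let $w$ solve $L\Lb w=r^{-2}\Delta_\om w-f$, and let $\chi=\chi(u)$ and $\eta=\eta(\om)$ be Lipschitz. Multiplying by $\chi\eta w_t$ gives
\begin{equation}\label{eq:idw}
\frac{d}{dt}\int\chi\eta\,e_0[w]=\frac12\int\chi'\eta\big(|Lw|^2+|\nabb w|^2\big)-\int\frac\chi r\,w_t\,\nabla_\om\eta\cdot\nabb w-\int\chi\eta\,w_tf .
\end{equation}
For $w=\psi$ we have $N\psi_t=\frac12\pa_tV$, and the identity becomes
\begin{equation}\label{eq:ide}
\frac{d}{dt}\int\chi\eta\,e=\frac12\int\chi'\eta\,\ell-\int\frac\chi r\,\psi_t\,\nabla_\om\eta\cdot\nabb\psi .
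\end{equation}

The next proposition is the $r$-weighted estimate of \cite{DR,Y1}, taken at the endpoint weight $r^{p-1}$.

\begin{Prop}\label{prop:w}
Let $2<p<3$ and $\cE_{0,p-1}<\infty$. For every $U>0$,
\begin{equation}\label{eq:w}
\sup_{t\geq0}\int r^{p-1}\ell+\iint\big(\ell+r^{p-4}|\nabla_\om\psi|^2\big)+\frac1U\iint_{|u|\leq U}r^{p-1}|L\psi|^2\leq C\cE_{0,p-1},
\end{equation}
where $C$ depends only on $p$. In particular the measure $\nu$ in \eqref{eq:nu} is finite on $\{|u|\leq U\}$. Moreover
\begin{equation}\label{eq:tight}
\lim_{U\to\infty}\ \sup_{t\geq0}\int_{|u|\geq U}e=0 .
\end{equation}
\end{Prop}
\begin{proof}
Let $1\leq\alpha\leq p-1$ and multiply \eqref{eq:psi} by $2r^\alpha L\psi$. Up to a divergence on the sphere,
\[
\Lb\big(r^\alpha|L\psi|^2\big)+L\big(r^\alpha(|\nabb\psi|^2+V)\big)+r^{\alpha-1}J_\alpha=0,\qquad J_\alpha=\alpha|L\psi|^2+(2-\alpha)|\nabb\psi|^2+(p-1-\alpha)V .
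\]
Integrate over $\{0\leq t\leq T,\ u\leq u_1\}$. There is no boundary term at $r=0$, so
\[
\int_{t=T,\,u\leq u_1}r^\alpha\ell+2\int_{u=u_1,\,t\leq T}r^\alpha|L\psi|^2\,dt\,d\om+\iint_{t\leq T,\,u\leq u_1}r^{\alpha-1}J_\alpha=\int_{t=0,\,u\leq u_1}r^\alpha\ell .
\]
By Hardy's inequality the right side is at most $C\cE_{0,p-1}$. Since $p>2$, the choice $\alpha=1$ bounds $\iint\ell$. Since $p<3$, the choice $\alpha=p-1$ bounds the other terms in \eqref{eq:w}. For the last of them, integrate over $u_1\in[-U,U]$.

For \eqref{eq:tight}, use \eqref{eq:ide} with $\eta=1$. If $\chi$ increases linearly from $0$ to $1$ on $[U,2U]$, we get $\int_{u\geq2U}e\leq U^{-1}\iint\ell$. If $\chi$ decreases from $1$ to $0$ on $[-2U,-U]$, we get $\int_{u\leq-2U}e\leq\int_{t=0,\,r\geq U}e$.
\end{proof}

\section{Asymptotic pointwise behavior of the solutions}

In this section the data are as in Theorem \ref{thm:pt}, so that $\beta=\frac{\gamma-1}{2}>\frac{3-p}{p-1}$. Far outside the light cone the problem is perturbative.

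\begin{Prop}\label{prop:ext}
There is $U_0\geq1$ such that $|\psi|\leq2C_0|u|^{-\beta}$ for $u\leq-U_0$. Consequently
\begin{equation}\label{eq:ext}
\iint_{u\leq-U_0,\ t\geq0}\ \sup_\om|N|\,du\,dr<\infty .
\end{equation}
\end{Prop}
\begin{proof}
Note that $r\geq|u|$ in this region, and that for $\lambda\geq1$
\[
\int_{-\infty}^{-\lambda}\int_{|u|}^\infty r^{1-p}|u|^{-p\beta}\,dr\,du=C\lambda^{3-p-p\beta},\qquad 3-p-p\beta<-\beta .
\]
Suppose that $|\psi|\geq2C_0|u|^{-\beta}$ somewhere in $\{u\leq-U_0\}$, and let $q$ be such a point with the least value of $v$. By \eqref{eq:rep} and Lemma \ref{lem:lin},
\[
|\psi(q)|\leq C_0|u_0|^{-\beta}+CC_0^p|u_0|^{3-p-p\beta}.
\]
This is a contradiction when $U_0$ is large. The first display then gives \eqref{eq:ext}.
\end{proof}

It suffices to prove Theorem \ref{thm:pt} for $U\geq U_0$, and we fix such a $U$. Call a direction $\om_*$ \emph{regular} if $\psi$ is bounded on $\{u\leq U,\ \om\in O\}$ for some neighborhood $O$ of $\om_*$. Let $\Sigma_U$ be the closed set of directions that are not regular. For $\tau\geq36U$ define, in the coordinates $(u,r,\om)$,
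\[
B_\tau=B\big(\om_*,6\sqrt{U/\tau}\big),\qquad Q_\tau=Q_\tau(\om_*)=[-U,U]\times[\tau,4\tau]\times B_\tau .
\]
We also set $\kappa=\frac{p-2}{p-1}>0$, and record that
\begin{equation}\label{eq:kappa}
3-p-\frac{d_1}{2}=2\kappa,\qquad 2-p+p\kappa=\kappa,\qquad 2-p+2\kappa=(3-p)\kappa .
\end{equation}

\begin{Lem}\label{lem:circle}
For $0<\vartheta\leq\rho\leq1$ and every continuous $f\in H^1(\Sp)$,
\[
\langle f^2\rangle_{\om_0,\vartheta}\leq C\rho^{-2}\int_{B(\om_0,\rho)}f^2\,d\om+C\log\frac{2\rho}{\vartheta}\int_{B(\om_0,\rho)}|\nabla_\om f|^2\,d\om .
\]
\end{Lem}
\begin{proof}
Use polar coordinates $(\theta,\varphi)$ around $\om_0$ with $\theta=|\om-\om_0|$. Then $d\om=\theta\,d\theta\,d\varphi$, and $|\pa_\theta f|\leq2|\nabla_\om f|$ for $\theta\leq1$. For $\vartheta'\in[\rho/2,\rho]$ the Cauchy--Schwarz inequality gives
\[
|f(\vartheta,\varphi)-f(\vartheta',\varphi)|^2\leq\log\frac{2\rho}{\vartheta}\int_0^\rho|\pa_\theta f|^2\,\theta\,d\theta .
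\]
Average over $\vartheta'$ and $\varphi$.
\end{proof}

The main step is the following criterion.

\begin{Prop}\label{prop:eps}
There is $\ep>0$, depending only on $p$ and $U$, such that $\om_*$ is regular whenever
\begin{equation}\label{eq:small}
\nu\big(Q_\tau(\om_*)\big)\leq\ep\,\tau^{-d_1/2}\quad\text{for all sufficiently large }\tau .
\end{equation}
\end{Prop}
\begin{proof}
In this proof $C$ depends only on $p$ and $U$.

\emph{Step 1: the size of $\psi$ in $L^2(Q_\tau)$.}
The set $[\tau,4\tau]\times B_\tau$ has $dr\,d\om$-measure $108\pi U$, independently of $\tau$. Let $m_\tau(u)$ be the mean of $\psi(u,\cdot)$ over it. Apply the rescaled Poincar\'e inequality for each $u$. By \eqref{eq:kappa} and \eqref{eq:small}, for large $\tau$,
\[
\iint_{Q_\tau}|\psi-m_\tau|^2\leq C\iint_{Q_\tau}\big(\tau^2|L\psi|^2+\tau^{-1}|\nabla_\om\psi|^2\big)\leq C\tau^{3-p}\nu(Q_\tau)\leq C\ep\,\tau^{2\kappa}.
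\]
The set $[2\tau,4\tau]\times B_{2\tau}$ is a fixed fraction of both $[\tau,4\tau]\times B_\tau$ and $[2\tau,8\tau]\times B_{2\tau}$. Therefore
\[
\|m_{2\tau}-m_\tau\|_{L^2(-U,U)}\leq C\sqrt\ep\,\tau^\kappa .
\]
Since $\kappa>0$, summing this geometric series gives $\|m_\tau\|_{L^2}\leq C\sqrt\ep\,\tau^\kappa+O(1)$. Hence there is a dyadic $\tau_1\geq36U$ such that
\begin{equation}\label{eq:L2}
\iint_{Q_\tau}\big(\psi^2+\tau^{-1}|\nabla_\om\psi|^2\big)\leq C\ep\,\tau^{2\kappa},\qquad\forall\,\tau\geq\tau_1 .
\end{equation}

\emph{Step 2: a domain adapted to backward cones.}
Let $T>\tau_1$ be a large dyadic number. On $\{|u|\leq U,\ r\geq\tau_1\}$ put $s=(v-U)^{-1}$, so that $\frac1{2r}\leq s\leq\frac1r$. Define
\[
\mathcal D=\Big\{|u|\leq U,\quad r\geq\tau_1,\quad|\om-\om_*|\leq T^{-1/2}+2\sqrt{(U-u)s}\Big\}.
\]
Let $q\in\mathcal D$, and write $s_0=s(q)$. Consider a point $(u,r,\om)$ that occurs in the integral \eqref{eq:rep} and satisfies $u\geq-U$ and $r\geq\tau_1$. By \eqref{eq:theta},
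\[
|\om-\om_0|^2=\frac{(u_0-u)(s-s_0)}{rs\cdot r_0s_0}\leq4(u_0-u)(s-s_0).
\]
By the Cauchy--Schwarz inequality,
\[
\sqrt{(U-u_0)s_0}+\sqrt{(u_0-u)(s-s_0)}\leq\sqrt{(U-u)s}.
\]
So this point also belongs to $\mathcal D$.

\emph{Step 3: the bound on $\mathcal D$.}
Let $K=\delta T^\kappa$, with $\delta>0$ to be chosen. We claim that $|\psi|<K$ on $\mathcal D$. If not, choose $q\in\mathcal D$ with $|\psi(q)|\geq K$ and with the least value of $v$. By Step 2, $|\psi|\leq K$ on the circles in \eqref{eq:rep} for almost every $(u,r)\in\mathcal R(q)$ with $u\geq-U$ and $r\geq\tau_1$. We estimate \eqref{eq:rep} in pieces.

The term $\psi^{lin}(q)$ and the part of the integral where $u\leq-U$ or $r\leq\tau_1$ are bounded by a constant $C_1$ that depends on neither $q$ nor $T$. This follows from Lemma \ref{lem:lin}, from \eqref{eq:ext}, and from the continuity of $\phi$. The part where $|u|\leq U$ and $r\geq T$ is at most $CK^pT^{2-p}$.

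It remains to consider, for $\tau_1\leq\tau\leq T/2$, the sets
\[
\mathcal R_\tau=\mathcal R(q)\cap\{u\geq-U,\ \tau\leq r\leq2\tau\}.
\]
Put $\sigma=\tau/T\leq\frac12$. Let $Z_\tau$ be the subset of $\mathcal R_\tau$ where $u_0-u\leq\sigma$ or $v_0-v\leq\sigma r_0$. The second condition forces $2r\geq\frac32r_0$, hence $r_0\leq3\tau$. For each $u$ it confines $r$ to an interval of length $\sigma r_0/2$. So $Z_\tau$ has area at most $C\sigma\tau$, and
\begin{equation}\label{eq:Z}
\iint_{Z_\tau}\langle|N|\rangle_{\om_0,\vartheta}\,du\,dr\leq CK^p\tau^{2-p}\sigma=CK^pT^{2-p}\sigma^{3-p}.
\end{equation}

On $\mathcal R_\tau\setminus Z_\tau$, formula \eqref{eq:theta} gives
\[
\frac{\sigma}{\sqrt{2\tau}}\leq\vartheta\leq\rho:=2\sqrt{U/\tau}.
\]
If $\mathcal R_\tau$ is not empty, then $s_0\leq s\leq1/\tau$ on it, and so $|\om_0-\om_*|\leq(1+2\sqrt{2U})\tau^{-1/2}$. It follows that $B(\om_0,\rho)\subset B_\tau$. We now use $|\psi|^p\leq K^{p-2}\psi^2$, Lemma \ref{lem:circle}, \eqref{eq:L2} and \eqref{eq:kappa}:
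\begin{align}
\iint_{\mathcal R_\tau\setminus Z_\tau}\langle|N|\rangle_{\om_0,\vartheta}\,du\,dr
&\leq CK^{p-2}\tau^{1-p}\log\frac2\sigma\iint_{Q_\tau}\big(\tau\psi^2+|\nabla_\om\psi|^2\big)\notag\\
&\leq C\ep K^{p-2}T^{(3-p)\kappa}\,\sigma^{(3-p)\kappa}\log\frac2\sigma .\label{eq:notZ}
\end{align}

Since $2<p<3$, both \eqref{eq:Z} and \eqref{eq:notZ} can be summed over dyadic $\sigma\leq\frac12$. By \eqref{eq:kappa}, $K^pT^{2-p}=\delta^{p-1}K$ and $K^{p-2}T^{(3-p)\kappa}=\delta^{p-3}K$. Altogether,
\[
|\psi(q)|\leq C_1+C\big(\delta^{p-1}+\ep\,\delta^{p-3}\big)K .
\]
Choose $\delta$ with $C\delta^{p-1}\leq\frac14$, and then $\ep$ with $C\ep\delta^{p-3}\leq\frac14$. These choices depend only on $p$ and $U$. Finally take $T$ so large that $C_1\leq\frac14\delta T^\kappa$. Then $|\psi(q)|\leq\frac34K$, a contradiction.

Thus $\psi$ is bounded on $\mathcal D$, which contains $\{|u|\leq U,\ r\geq\tau_1,\ |\om-\om_*|\leq T^{-1/2}\}$. By Proposition \ref{prop:ext} and the continuity of $\phi$, the direction $\om_*$ is regular.
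\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pt}]
By Proposition \ref{prop:w}, the quantity $\nu_R=\nu(\{|u|\leq U,\ r\geq R\})$ tends to $0$ as $R\to\infty$. If $p\geq1+\sqrt2$ then $d_1\leq0$, and \eqref{eq:small} holds for every direction. So $\Sigma_U$ is empty.

Let $p<1+\sqrt2$, and fix a large $R$. By Proposition \ref{prop:eps}, for each $\om\in\Sigma_U$ there is $\tau\geq R$ with $\nu(Q_\tau(\om))>\ep\tau^{-d_1/2}$. Vitali's covering lemma selects among the corresponding caps a disjoint family $B(\om_i,6\sqrt{U/\tau_i})$ whose fivefold enlargements cover $\Sigma_U$. The sets $Q_{\tau_i}(\om_i)$ are then disjoint, so
\[
\sum_i\tau_i^{-d_1/2}\leq\ep^{-1}\nu_R .
\]
Letting $R\to\infty$ gives $\mathcal H^{d_1}(\Sigma_U)=0$. This proves (i).

For (ii), compactness shows that $\psi$ is bounded on $\{u\leq U,\ \om\in A\}$. There $t\leq r+U$, and $\phi$ is bounded on compact sets.

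For (iii), let $r_0\to\infty$ and $(u_0,\om_0)\to(u_1,\om_1)$, with $u_0\leq U$ and $\om_1$ regular. In \eqref{eq:rep} the indicator of $\mathcal R(q)$ converges almost everywhere, and $\vartheta^2\to2(u_1-u)/r$. Hence the integrand converges almost everywhere. For $u\geq-U$ and large $r$ we have $\vartheta\leq2\sqrt{U/r}$. The circles then lie in a neighborhood of $\om_1$ on which $\psi$ is bounded, so the integrand is $O(r^{1-p})$. The rest of the integrand is dominated by \eqref{eq:ext} and by continuity.

By dominated convergence and Lemma \ref{lem:lin}, $\psi(q)$ tends to a limit $\Psi(u_1,\om_1)$ that does not depend on the approach. This implies that $\Psi$ is continuous and that the convergence is locally uniform.
\end{proof}

\section{Asymptotic behavior in the energy norm}

We now assume only $\cE_{0,p-1}<\infty$. A function at time $t$ is regarded as a function of $(u,\om)$, extended by zero to $u>t$. Then $L$ is the time derivative at fixed $u$, and $\pa_u=-\pa_r$. The notation $\psi_t$ keeps its usual meaning.

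Let $\chi(u)$ be smooth, with $0\leq\chi\leq1$ and support in $|u|\leq U$. Put $I=[-U-1,U+1]$ and $I'=[-U-2,U+2]$. Implicit constants in this section may depend on $\phi$ and $\chi$. By \eqref{eq:w}, for $t\geq T_0=2U+10$,
\begin{equation}\label{eq:strip}
\int_{I'\times\Sp}\big(t^{p-1}\ell+t^{p-3}|\nabla_\om\psi|^2+|\psi|^{p+1}\big)\les1 .
\end{equation}

\subsection*{The free wave and the defect measure}

Since $p>2$, the Cauchy--Schwarz inequality and \eqref{eq:w} show that $\int_{T_0}^\infty|L\psi|\,dt$ belongs to $L^2(I'\times\Sp)$. Hence
\begin{equation}\label{eq:max}
\sup_{t\geq T_0}|\psi|\in L^2(I'\times\Sp),
\end{equation}
and $\psi(t)$ converges in $L^2_{loc}(\R\times\Sp)$ to a function $\Psi$. By \eqref{eq:strip} and \eqref{eq:tight} we have $\int\ell\to0$, so \eqref{eq:e0} gives $\int|e-\psi_t^2|\to0$. As $\psi_t=\pa_u\psi+L\psi$ is bounded in $L^2$, it follows that
\[
\psi_t\rightharpoonup G:=\pa_u\Psi\quad\text{weakly in }L^2(\R\times\Sp).
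\]

For Lipschitz $\eta$ with $|\eta|\leq1$, the identity \eqref{eq:ide} and \eqref{eq:strip} give
\begin{equation}\label{eq:transport}
\Big|\frac d{dt}\int\chi\eta\,e\Big|\les t^{1-p}+t^{-\frac{p+1}{2}}\operatorname{Lip}\eta .
\end{equation}
The right side is integrable. So $\int\chi\eta\,e\to\int\eta\,d\mu^\chi$ for some finite measure $\mu^\chi$ and all continuous $\eta$. By the weak convergence of $\psi_t$,
\[
\lim_{t\to\infty}\int\chi\eta\,|\psi_t-G|^2=\int\eta\,d\mu_*^\chi,\qquad\text{where }\ \mu_*^\chi=\mu^\chi-\Big(\int\chi G^2du\Big)d\om\geq0 .
\]
Take cutoffs $\chi_n$ increasing to $1$. Then $\mu_*^{\chi_n}$ increases to a finite measure $\mu_*$, and \eqref{eq:tight} shows that $\int\eta|\psi_t-G|^2\to\int\eta\,d\mu_*$.

Let $\phi_+$ be the free wave in \eqref{eq:rad}. For $g\in\dot H^1(\R^3)$ and almost every $\om$ we have $\int|r\pa_rg|^2dr=\int|\pa_r(rg)|^2dr$. Therefore
\[
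\frac12\int_{\R^3}\eta\,|\nabla_{t,x}(\phi-\phi_+)|^2dx=\int\eta\,e_0[\psi-\psi_+]=\int\eta\,|\psi_t-G|^2+o(1).
\]
This proves \eqref{eq:defect}. It remains to prove (i) and (ii) for each $\mu_*^\chi$.

For $0<h\leq1$ define the time average $A_hg(t,x)=h^{-1}\int_0^hg(t+\sigma,x)\,d\sigma$, and set
\[
z=A_h\psi,\qquad w=\psi-z .
\]
These functions solve \eqref{eq:psi} with $N$ replaced by $A_hN$ and by $f=N-A_hN$ respectively. We use three properties. First, by \eqref{eq:strip} and energy conservation, uniformly in $h$,
\begin{equation}\label{eq:zw}
\int_{|u|\leq U}\big(|Lz|^2+|\nabb z|^2+|Lw|^2+|\nabb w|^2\big)\les t^{1-p},\qquad\int\big(e_0[z]+e_0[w]\big)\les1 .
\end{equation}
Second, for fixed $T$ we have $\int_{t=T}e_0[w]\to0$ as $h\to0$, by continuity in time. Third, $z_t=h^{-1}\big(\psi(t+h,x)-\psi(t,x)\big)$, so as $t\to\infty$
\begin{equation}\label{eq:Gh}
z_t\to G_h:=h^{-1}\big(\Psi(u+h,\om)-\Psi(u,\om)\big)\quad\text{strongly in }L^2_{loc}.
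\end{equation}
Moreover $G_h\to G$ in $L^2$ as $h\to0$.

\begin{Lem}\label{lem:sob}
Let $B$ be a cap of radius $\Theta\leq1$, or let $B=\Sp$ and $\Theta=1$. For $g\in H^1(I\times B)$ let $\bar g(u)$ be its mean over $B$, and put
\[
M=\int\big(|\pa_ug|^2+g^2\big),\qquad H=\int|\nabla_\om g|^2,\qquad P=\int|g|^{p+1},
\]
with integrals and norms over $I\times B$. Let $a=\frac{p-1}{5-p}$ and $c=\frac{p-1}{p+3}$. Then, uniformly in $B$,
\begin{align}
\|g-\bar g\|_{L^6}^3&\les M^{1/2}H,\label{eq:L6}\\
\|g\|_{L^{2p}}^p&\les M^{a/2}H^aP^{(1-a)/2}+\Theta^{-2c}M^{c/2}P^{(1+c)/2}.\label{eq:L2p}
\end{align}
\end{Lem}
\begin{proof}
Let $\tilde g=g-\bar g$. For each $u$, the scale invariant Gagliardo--Nirenberg inequality for functions of mean zero gives $\int_B\tilde g^6\les\int_B\tilde g^4\int_B|\nabla_\om g|^2$. Also
\[
\sup_u\int_B\tilde g^4\les\int|\tilde g|^3\big(|\pa_u\tilde g|+|\tilde g|\big)\les\|\tilde g\|_{L^6}^3M^{1/2}.
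\]
These two bounds give \eqref{eq:L6}. Since $2p=6a+(p+1)(1-a)$, H\"older's inequality then bounds $\|\tilde g\|_{L^{2p}}^p$ by the first term of \eqref{eq:L2p}. For the mean,
\[
\sup_u|\bar g|^{\frac{p+3}{2}}\les\int_I|\bar g|^{\frac{p+1}{2}}\big(|\bar g'|+|\bar g|\big)du\les\Theta^{-2}(PM)^{1/2},\qquad\|\bar g\|_{L^{2p}}^{2p}\leq P\sup_u|\bar g|^{p-1}.
\]
This gives the second term.
\end{proof}

\subsection*{The case $p\geq\frac73$}

Let $k(t)=1+\int_{I\times\Sp}|\nabla_\om\psi|^2$. By \eqref{eq:w} and $p<3$ we have $\int_{T_0}^\infty t^{p-4}k\,dt<\infty$, and therefore
\[
\frac1\tau\int_\tau^{2\tau+1}k\,dt=o(\tau^{3-p}).
\]
By \eqref{eq:L6} with $B=\Sp$, we have $\|\psi(t)\|^3_{L^6(I\times\Sp)}\les k(t)$; the mean of $\psi$ is bounded because $M\les1$.

Fix $0\leq\sigma\leq h$, and write $\psi^\sigma(t,x)=\psi(t+\sigma,x)$ and $N^\sigma(t,x)=N(t+\sigma,x)$. Then
\[
\|\psi^\sigma-\psi\|_{L^2}\les h,\qquad|N^\sigma-N|\les r^{1-p}\big(|\psi|+|\psi^\sigma|\big)^{\frac{3(p-1)}2}|\psi^\sigma-\psi|^{\frac{3-p}{2}} .
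\]
H\"older's inequality gives
\[
\|N^\sigma-N\|_{L^2(|u|\leq U)}\les t^{1-p}h^{\frac{3-p}{2}}\big(k(t)+k(t+\sigma)\big)^{\frac{p-1}{2}} .
\]
Average over $\sigma$ and integrate in $t$. Since $\frac{p-1}{2}<1$, we obtain, uniformly in $h$,
\[
\int_\tau^{2\tau}\|f\|_{L^2(|u|\leq U)}\,dt\leq h^{\frac{3-p}{2}}\,o\big(\tau^{\frac{1+2p-p^2}{2}}\big)\leq h^{\frac{3-p}{2}}\,o\big(\tau^{\frac{(3-p)(p-2)}{2}}\big).
\]
The last inequality is where $p\geq\frac73$ is used.

Fix $\Lambda>1$, and let $T_h=(\Lambda/h)^{1/(p-2)}$. The last exponent is positive, so summing over $\tau\leq T_h$ shows that $\int_T^{T_h}\|f\|_{L^2(|u|\leq U)}dt\to0$ as $h\to0$, for every fixed $T\geq T_0$. By \eqref{eq:idw} with $\eta=1$ and \eqref{eq:zw},
\[
\limsup_{h\to0}\int_{t=T_h}\chi\,e_0[w]\les T^{2-p}.
\]
Since $T$ is arbitrary, the left side is zero. As $z=\psi-w$, it follows that
\begin{equation}\label{eq:zTh}
\lim_{h\to0}\int_{t=T_h}\chi\,e_0[z]=\mu^\chi(\Sp).
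\end{equation}

After time $T_h$ the energy of $z$ hardly changes. Indeed, \eqref{eq:strip} bounds $z_t$ in $L^{p+1}(|u|\leq U)$ by $Ch^{-1}$, and it bounds $A_hN$ in the dual space by $Ct^{1-p}$. So \eqref{eq:idw} gives
\[
\int_{T_h}^\infty\Big|\frac d{dt}\int\chi\,e_0[z]\Big|\,dt\les h^{-1}T_h^{2-p}=\Lambda^{-1}.
\]
By \eqref{eq:e0}, \eqref{eq:zw} and \eqref{eq:Gh}, $\int\chi\,e_0[z]\to\int\chi G_h^2$ as $t\to\infty$. Letting $h\to0$ and using \eqref{eq:zTh}, we get
\[
\mu^\chi(\Sp)\leq\int\chi G^2+C\Lambda^{-1}.
\]
Since $\Lambda$ is arbitrary, $\mu_*^\chi=0$. This proves Theorem \ref{thm:en}(i).

\subsection*{The case $p<\frac73$}

Fix $d\in(d_0,2)$, and let $a,c$ be as in Lemma \ref{lem:sob}. A direct computation shows that each of the inequalities
\[
a\Big(3-p-d\,\frac{p-1}{2}\Big)<p-2,\qquad c\,(2-d)\frac{p-1}{2}<p-2
\]
is equivalent to $d>d_0$. We can therefore choose $0<\ep<\min\{p-2,\frac12\}$ so small that $\Theta=\Theta_\tau=\tau^{-\frac{p-1}{2}+\ep}$ satisfies
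\begin{equation}\label{eq:choice}
\tau^{a(3-p)}\Theta^{da}+\Theta^{(d-2)c}\leq2\tau^{p-2-\ep}.
\end{equation}

\emph{Step 1: good and bad caps.}
For each $\tau\geq T_0$, cover $\Sp$ by caps $B_i$ of radius $\Theta$ whose doubles $2B_i$ have bounded overlap. Set
\[
M_i=\sup_{\tau\leq t\leq2\tau+1}\int_{I\times B_i}(e+\psi^2).
\]
We claim that $\sum_iM_i\les1$, uniformly in $\tau$. For the term $\psi^2$ this follows from \eqref{eq:max}. For the term $e$, apply \eqref{eq:ide} with a cutoff in $u$ that equals $1$ on $I$ and is supported in $I'$, and with a cutoff in $\om$ that equals $1$ on $B_i$ and is supported in $2B_i$. Summing over $i$ and using \eqref{eq:strip}, we bound the contribution of $e$ by a multiple of
\[
\int_{t=\tau}e+\int_\tau^{2\tau+1}\!\!\int_{I'\times\Sp}\Big(\ell+\frac{|\psi_t||\nabb\psi|}{t\,\Theta}\Big)dt\les1+\tau^{2-p}+\tau^{-\ep}.
\]
This proves the claim.

Call $B_i$ \emph{bad} if $M_i>\Theta^d$, and \emph{good} otherwise. There are $O(\Theta^{-d})$ bad caps. Let $W_\tau$ be the union of their doubles. Let $\zeta_\tau$ be the minimum of $1$ and $\Theta^{-1}$ times the distance to the union of the bad caps, with $\zeta_\tau=1$ if there are none. Then $\zeta_\tau=1$ outside $W_\tau$. Fix a dyadic $\tau_0\geq T_0$ and put
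\[
\eta_\tau=\prod_{\tau_0\leq\tau'\leq\tau}\zeta_{\tau'} .
\]
These functions decrease in $\tau$ to a limit $\eta_\infty$. Each $\eta_\tau$ vanishes outside the good caps of scale $\tau$, and
\[
\operatorname{Lip}\eta_\tau\leq\sum_{\tau_0\leq\tau'\leq\tau}\Theta_{\tau'}^{-1}\les\Theta_\tau^{-1}.
\]

\emph{Step 2: the transfer of energy over good caps.}
For $\tau\leq t'\leq2\tau+1$ let
\[
Y_i(t')=\int_{I\times B_i}\big(|\psi|^{p+1}+\tau^{p-3}|\nabla_\om\psi|^2\big)(t').
\]
By \eqref{eq:strip}, $\sum_iY_i(t')\les1$. By \eqref{eq:L2p},
\[
M_i^{1/2}\|N(t')\|_{L^2(I\times B_i)}\les\tau^{1-p}\Big(\tau^{a(3-p)}(M_iY_i)^{\frac{1+a}{2}}+\Theta^{-2c}(M_iY_i)^{\frac{1+c}{2}}\Big).
\]
For $b\in\{a,c\}\subset(0,1)$, H\"older's inequality gives
\[
\sum_{i\ \rm good}(M_iY_i)^{\frac{1+b}{2}}\leq\Theta^{db}\sum_iM_i^{\frac{1-b}{2}}Y_i^{\frac{1+b}{2}}\les\Theta^{db}.
\]
Now let $\tau\leq t\leq2\tau$. The norm of $w_t$ in $L^2([-U,U]\times B_i)$ is $O(M_i^{1/2})$, and $f$ is a difference of averages of $N$ over times in $[t,t+1]$. So \eqref{eq:choice} yields
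\[
\int\chi\eta_\tau|w_t||f|\les\tau^{-1-\ep}.
\]
By \eqref{eq:zw}, the other terms on the right side of \eqref{eq:idw} with $\eta=\eta_\tau$ are bounded by a multiple of $\tau^{1-p}+\Theta^{-1}\tau^{-\frac{p+1}2}\les\tau^{-1-\ep}$.

Integrate over consecutive dyadic intervals, and use $\eta_{2\tau}\leq\eta_\tau$ at their endpoints. For dyadic $\tau\geq T\geq\tau_0$ we obtain
\[
\int_{t=\tau}\chi\eta_\tau\,e_0[w]\leq\int_{t=T}e_0[w]+CT^{-\ep},
\]
with $C$ independent of $h$.

\emph{Step 3: conclusion.}
Write $\psi_t-G=w_t+(z_t-G_h)+(G_h-G)$. Let $\tau\to\infty$, then $h\to0$, and then $T\to\infty$. By Step 2 and \eqref{eq:Gh},
\[
\lim_{\tau\to\infty}\int_{t=\tau}\chi\eta_\tau|\psi_t-G|^2=0 .
\]
Hence $\int_{t=\tau}\chi\eta_\tau e\to\int\chi\eta_\infty G^2$. On the other hand, integrating \eqref{eq:transport} from $\tau$ to $\infty$ gives
\[
\Big|\int_{t=\tau}\chi\eta_\tau e-\int\eta_\tau\,d\mu^\chi\Big|\les\tau^{2-p}+\tau^{-\ep}.
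\]
Therefore $\int\eta_\infty\,d\mu_*^\chi=0$. Since $\eta_\infty=1$ outside $\bigcup_{\tau\geq\tau_0}W_\tau$, and $\tau_0$ is arbitrary, $\mu_*^\chi$ is carried by
\[
W=\bigcap_{\tau_0}\bigcup_{\tau\geq\tau_0}W_\tau .
\]
The set $W_\tau$ consists of $O(\Theta_\tau^{-d})$ caps of radius $2\Theta_\tau$, and $\sum_\tau\Theta_\tau^{d'-d}<\infty$ for every $d'>d$. So $W$ has Hausdorff dimension at most $d$.

Finally, intersect these sets along a sequence $d\downarrow d_0$, and take the union over the cutoffs $\chi_n$. The result is a Borel set of dimension at most $d_0$ that carries $\mu_*$. This completes the proof of Theorem \ref{thm:en}. \qed

\begin{thebibliography}{99}

\bibitem{BS} R.~Bieli and N.~Szpak. Large data pointwise decay for defocusing semilinear wave equations. arXiv:1002.3623.

\bibitem{CKN} L.~Caffarelli, R.~Kohn, and L.~Nirenberg. Partial regularity of suitable weak solutions of the Navier--Stokes equations. \emph{Comm. Pure Appl. Math.}, 35:771--831, 1982.

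\bibitem{CET} P.~Constantin, W.~E, and E.~Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.}, 165:207--209, 1994.

\bibitem{DR} M.~Dafermos and I.~Rodnianski. A new physical-space approach to decay for the wave equation with applications to black hole spacetimes. In \emph{XVIth International Congress on Mathematical Physics}, pages 421--432. World Scientific, 2010.

\bibitem{DKM} T.~Duyckaerts, C.~Kenig, and F.~Merle. Scattering profile for global solutions of the energy-critical wave equation. arXiv:1601.02107.

\bibitem{Fr} F.~G. Friedlander. Radiation fields and hyperbolic scattering theory. \emph{Math. Proc. Cambridge Philos. Soc.}, 88:483--515, 1980.

\bibitem{GV} J.~Ginibre and G.~Velo. The global Cauchy problem for the nonlinear Klein--Gordon equation. \emph{Math. Z.}, 189:487--505, 1985.

\bibitem{John} F.~John. Blow-up of solutions of nonlinear wave equations in three space dimensions. \emph{Manuscripta Math.}, 28:235--268, 1979.

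\bibitem{Jorgens} K.~J\"orgens. Das Anfangswertproblem im Grossen f\"ur eine Klasse nichtlinearer Wellengleichungen. \emph{Math. Z.}, 77:295--308, 1961.

\bibitem{Kadar} I.~Kadar. Small data nonlinear wave equation numerology: the role of asymptotics. arXiv:2302.07312.

\bibitem{Pecher} H.~Pecher. Decay of solutions of nonlinear wave equations in three space dimensions. \emph{J. Funct. Anal.}, 46:221--229, 1982.

\bibitem{Shen} R.~Shen. Exterior scattering of non-radial solutions to energy subcritical wave equations. arXiv:2009.13991.

\bibitem{Strauss} W.~Strauss. Decay and asymptotics for $\Box u=F(u)$. \emph{J. Funct. Anal.}, 2:409--457, 1968.

\bibitem{TY} Y.~Tsutsumi and K.~Yajima. The asymptotic behavior of nonlinear Schr\"odinger equations. \emph{Bull. Amer. Math. Soc.}, 11:186--188, 1984.

\bibitem{WY} D.~Wei and S.~Yang. On the defocusing semilinear wave equations in three space dimension with small power. arXiv:2104.11419.

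\bibitem{Y1} S.~Yang. Global behaviors of defocusing semilinear wave equations. arXiv:1908.00606.

\bibitem{Y2} S.~Yang. Pointwise decay for semilinear wave equations in $\R^{1+3}$. arXiv:1908.00607.

\end{thebibliography}

\end{document}
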